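# Non-uniqueness without forcing for the critical SQG and two-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Leray–Hopf solutions of the unforced critical surface quasi-geostrophic (SQG) equation on $\mathbb R^2$ are not unique. The datum is explicit, radial, bounded and compactly supported. The solutions are bounded, are smooth for $t>0$, and satisfy the energy equality. The construction works for every order of dissipation and for the whole family joining SQG to Navier–Stokes. It gives non-unique Leray–Hopf solutions of the unforced planar hypodissipative Navier–Stokes equations for every exponent below the classical one. It also gives non-unique solutions of the classical planar Navier–Stokes equations, smooth for $t>0$, from a compactly supported datum with $|u_0|\le C/|x|$. The proof uses no computer assistance.

## 1. Introduction

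Let $\Lambda=(-\Delta)^{1/2}$, $0\le\alpha\le1$ and $\beta>0$. On $\mathbb R^2$ consider
$$
\partial_t\theta+u\cdot\nabla\theta+\Lambda^\beta\theta=0,\qquad u=V\theta:=-\nabla^\perp\Lambda^{\alpha-2}\theta. \tag{1.1}
$$
For $\alpha=1$ this is the dissipative SQG equation, called *critical* when $\beta=1$. For $\alpha=0$ it is the vorticity form of the Navier–Stokes equations with dissipation $\Lambda^\beta$.

### 1.1 Previous results

**Dissipative SQG.** Resnick [27] constructed global Leray–Hopf solutions for $L^2$ data, and Marchand [21] did so for $\dot H^{-1/2}$ data. Their uniqueness has remained open.

For $\beta=1$, Leray–Hopf solutions are smooth for $t>0$ [6]. Uniqueness is known under smallness in $L^\infty_tBMO$ [22] and, on the torus, for Baire-generic $L^2$ data [30]. For $0<\beta<2$ the equation is locally well posed in $H^{2-\beta}$ [26].

Convex integration gives non-unique solutions of negative regularity, outside the Leray–Hopf class [5]. Albritton and Bradshaw [1] proposed large bounded self-similar solutions as candidates for non-uniqueness. The best result in the energy classes is due to Mengual and Solera [23], who prove non-uniqueness *with an external force*.

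**Navier–Stokes.** In the plane, Leray–Hopf solutions are unique for $\beta=2$. For $\beta<2$, Albritton and Colombo [3] proved non-uniqueness *with a force*. Hou and Song [16] constructed self-similar solutions as a step towards the unforced problem.

For $\beta=2$ and no force, non-uniqueness is known for weak solutions in $C_tL^q(\mathbb T^2)$, $q<2$ [9]. It is also known in $BMO^{-1}$ and in critical Besov spaces [8, 14, 25]. For planar data of size $1/|x|$, Albritton, Guillod, Korobkov and Ren [4] gave numerical evidence of non-uniqueness.

In three dimensions, unforced Leray–Hopf non-uniqueness is known for $\beta<2/3$ [11] and for $\beta=2$ [15, 17]. Unforced non-uniqueness for the planar Euler equations with $L^p$ vorticity was proved recently [10].

### 1.2 New results

Put $\gamma=\alpha-\beta$. Let $\chi\in C_c^\infty(\mathbb R^2)$ be radial, nonnegative and equal to $1$ near $0$, and let $c_*\in\mathbb R$. Our datum is
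$$
\theta_0(x)=K\mu^{1-\gamma}\chi(x)\Big(|x|^{\gamma}\cos(\mu\log|x|)-c_*\Big). \tag{1.2}
$$
If $\gamma\le-2$, the first term in the bracket means the real part of the homogeneous distribution $|x|^{\gamma+i\mu}$. The nonlinearity vanishes on radial functions, so $\bar\theta(t)=e^{-t\Lambda^\beta}\theta_0$ solves (1.1).

**Theorem 1.** *Let $0\le\alpha\le1$ and $\beta>0$. Suppose $K\ge K_0(\alpha,\beta)$ and $\mu\ge\mu_0(\alpha,\beta,K)$. Then there are $T>0$ and a solution $\theta\in C^\infty((0,T];H^\infty)$ of (1.1) that is non-radial at every $t\in(0,T]$ and satisfies*
$$
\|\theta(t)-\bar\theta(t)\|_{\dot H^{-1}\cap H^3}\le Ct^{\mu/(2\beta)},\qquad \|u\cdot\nabla\theta(t)\|_{L^2}\le C. \tag{1.3}
$$
*In particular, $\theta$ is a mild solution with datum $\theta_0$. Its rotations form a continuum of distinct solutions with this datum.*

**Corollary 2 (critical SQG).** *Let $\alpha=\beta=1$, with $K,\mu$ as above. The datum $\theta_0=K\mu\,\chi(x)\cos(\mu\log|x|)$ has a continuum of global solutions in*
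$$
L^\infty((0,\infty)\times\mathbb R^2)\cap C([0,\infty);L^2)\cap L^2(0,\infty;\dot H^{1/2}).
$$
*They are smooth for $t>0$ and satisfy the energy equality from time zero.*

**Corollary 3 (energy classes).** *Choose $c_*$ so that $\theta_0$ has mean zero. Then all the solutions in Theorem 1 belong to*
$$
C([0,T];\dot H^s)\cap L^2(0,T;\dot H^{s+\beta/2})\qquad\text{for all } -1\le s<1+\alpha-\beta .
$$
*Uniqueness fails without force, even among solutions satisfying the corresponding energy equality, for:*

1. *Resnick's solutions of SQG, for every $0<\beta<2$;*
2. *Marchand's solutions of SQG, for every $0<\beta<5/2$;*
3. *Leray–Hopf solutions of the planar Navier–Stokes equations, for every $0<\beta<2$.*

**Corollary 4 (classical 2D Navier–Stokes).** *There is a compactly supported divergence-free $u_0$, smooth away from $0$, with $|u_0|\le C/|x|$, from which the unforced Navier–Stokes equations on $\mathbb R^2$ have a continuum of global solutions. They are smooth for $t>0$ and satisfy*
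$$
\sup_{0<t\le T}\big(\|u(t)\|_{L^{2,\infty}}+t^{1/2}\|u(t)\|_{L^\infty}\big)<\infty,\qquad \lim_{t\to0}\|u(t)-e^{t\Delta}u_0\|_{H^4}=0 .
$$

Corollary 3 removes the force from the energy-class theorems of [3, 23]. The range of $\beta$ in item 3 is optimal. For SQG with $\beta<2$, the range of $s$ extends up to the well-posedness threshold of [26]. Corollaries 2 and 4 hold in the scale-critical spaces $L^\infty$ and $L^{2,\infty}$. We make no claim about inviscid SQG.

### 1.3 Method

We follow the vortex-instability scheme of Castro, Faraco, Mengual and Solera [7], which builds on Vishik [29] and Jia–Šverák [19]; see also [2]. On one angular mode, the linearization at a radial vortex is skew-adjoint plus compact. An inviscid instability persists in similarity variables at large amplitude. It then generates a second solution issuing from logarithmic time $-\infty$.

In [7], a force keeps the vortex self-similar. Here dissipation does that job. At time $t$ it has erased the oscillations of (1.2) inside the radius $r\approx\mu t^{1/\beta}$. Near that radius the flow resembles a sinusoidal (Kolmogorov) shear flow, which is unstable.

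The unstable region moves outward, so we need a Floquet multiplier rather than an eigenvalue. We obtain it by computing traces of powers of the period map as $\mu\to\infty$, in the spirit of Szegő's limit theorem. This requires only strong operator convergence and no spectral gap.

The continued fractions in §3 come from Meshalkin–Sinai [24]; see [13] for SQG. The saddle point in §3 is the classical criterion for absolute instability [18].

**Notation.** We write $\sigma=2-\alpha\in[1,2]$ and $z=\gamma+i\mu$. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the operator norm, and $\|\cdot\|_1$ denotes the trace norm.

## 2. The linearized equation

Let $\bar u=V\bar\theta$. The function $\bar\theta+w$ solves (1.1) exactly when
$$
\partial_tw+\Lambda^\beta w+\bar u\cdot\nabla w+Vw\cdot\nabla\bar\theta=-\iota\,Vw\cdot\nabla w \tag{2.1}
$$
with $\iota=1$. The case $\iota=0$ is the linearized equation.

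We work with even functions, $w(-x)=w(x)$. Their $L^2$ space is the orthogonal sum of the spaces $\mathcal H_n=\{f(r)e^{in\phi}\}\cap L^2$ with $n$ even. On $\mathcal H_n$ the linearized equation is
$$
\partial_tw+\Lambda^\beta w=in\,(b_\sigma-b_0\mathcal G_n)w,\qquad \mathcal G_n=r^{-\sigma}\Lambda^{-\sigma}|_{\mathcal H_n}, \tag{2.2}
$$
where $b_\nu=r^{\sigma-\nu-1}\partial_r\Lambda^{-\nu}\bar\theta$ for $\nu\in\{0,\sigma\}$. The right side is zero when $n=0$.

Away from the origin, the Fourier transform of $r^\zeta e^{in\phi}$ is
$$
2^{\zeta+2}\pi(-i)^{|n|}\,\frac{\Gamma(\frac{|n|+2+\zeta}2)}{\Gamma(\frac{|n|-\zeta}2)}\,k^{-2-\zeta}e^{in\phi}. \tag{2.3}
$$
Identify $\mathcal H_n$ with $L^2(\mathbb R)$ by $w=(2\pi)^{-1/2}r^{-1}f(\log r)e^{in\phi}$. By (2.3), for $|n|\ge2$ the dilation-invariant operator $\mathcal G_n$ becomes the Fourier multiplier
$$
g_n(\xi)=2^{-\sigma}\frac{\Gamma(\frac{|n|+1+i\xi}2)\,\Gamma(\frac{|n|+1-\sigma-i\xi}2)}{\Gamma(\frac{|n|+1-i\xi}2)\,\Gamma(\frac{|n|+1+\sigma+i\xi}2)}
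=(n^2+\xi^2)^{-\sigma/2}\big(1+O(|n|^{-1})\big). \tag{2.4}
$$
The last equality is Stirling's formula and is uniform in $\xi$. Since $\sigma\ge1$, it follows that
$$
\|r^{-\sigma}\partial_\phi\Lambda^{-\sigma}w\|\le C\|w\|\qquad\text{for even } w. \tag{2.5}
$$

Write $\widehat{\theta_0}(\xi)=2\pi\Theta(|\xi|)$. Then
$$
b_\nu(t,r)=-r^{\sigma-\nu-1}\int_0^\infty J_1(rk)\,k^{2-\nu}e^{-tk^\beta}\Theta(k)\,dk. \tag{2.6}
$$
Define the *model coefficients* $b^\circ_\nu$ by (2.6), with $\Theta$ replaced by
$$
\Theta^\circ(k)=-K\mu^{1-\gamma}\operatorname{Re}\frac{z\,k^{-2-z}}{m(z)},\qquad m(\zeta)=2^{-\zeta}\frac{\Gamma(1-\zeta/2)}{\Gamma(1+\zeta/2)}.
$$
By (2.3), this corresponds to the untruncated datum $K\mu^{1-\gamma}\operatorname{Re}|x|^z$. The integrals converge because $\gamma+\nu\le2-\beta<2$.

**Lemma 2.1.** *For fixed $K,\mu,\chi,c_*$, the functions $b_\nu-b^\circ_\nu$ are bounded on $\{t>0,\ r>0\}$.*

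*Proof.* Let $\Theta^\flat=\Theta-\Theta^\circ$. The quantity $|\Theta^\flat|+k|\partial_k\Theta^\flat|$ decays rapidly as $k\to\infty$, because $(1-\chi)|x|^z$ is a smooth symbol. For $k\le1$ it is $O(1+k^{-2-\gamma})$. Since $\alpha-\gamma=\beta>0$,
$$
\int_0^\infty k^{1+\alpha}\big(|\Theta^\flat|+k|\partial_k\Theta^\flat|\big)\,dk<\infty .
$$
For $\nu=\sigma$, use $|J_1(x)|\le x/2$. For $\nu=0$, write $J_1(rk)=r^{-1}\partial_k(1-J_0(rk))$, integrate by parts, and use $|1-J_0(x)|\le Cx^\alpha$. In both cases $|b_\nu-b_\nu^\circ|$ is at most a constant times the displayed integral. ∎

**Lemma 2.2.** *With $v=t\mu^\beta r^{-\beta}$,*
$$
t\,b^\circ_\nu(t,r)=K\mu^{\sigma-\nu}\operatorname{Re}\Big[\frac z\mu\, r^{i\mu}F_{\nu,\mu}(v)\Big]. \tag{2.7}
$$
*As $\mu\to\infty$, $F_{\nu,\mu}(v)\to ve^{-v}$ locally uniformly on $(0,\infty)$. Uniformly in $\mu\ge1$,*
$$
|F_{\sigma,\mu}(v)|\le C,\qquad |F_{0,\mu}(v)|+|vF_{0,\mu}'(v)|\le C\min\{v^{1/2},v^{-1/(2\beta)}\}. \tag{2.8}
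$$

*Proof.* Recall that $\int_0^\infty J_1(k)k^{-\zeta}dk=m(\zeta)$, with absolute convergence for $\frac12<\operatorname{Re}\zeta<2$. Choose $c>0$ with $\frac12<\gamma+\nu+\beta c<2$, and insert
$$
e^{-tk^\beta}=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=c}\Gamma(\zeta)(tk^\beta)^{-\zeta}d\zeta
$$
in the definition of $b_\nu^\circ$. Fubini's theorem gives (2.7) with
$$
F_{\nu,\mu}(v)=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=c}\Gamma(\zeta)v^{1-\zeta}R_\mu(\zeta)\,d\zeta,\qquad
R_\mu(\zeta)=\mu^{\nu+\beta\zeta}\frac{m(z+\nu+\beta\zeta)}{m(z)} .
$$
Stirling's formula gives $R_\mu(\zeta)\to1$ for each fixed $\zeta$. It also gives $|m(z)|\asymp\mu^{-\gamma}$, and $|m(x+iy)|\le C_x(1+|y|)^{-x}$ for $x\notin\{2,4,\dots\}$. Hence, on each vertical line free of poles, $|R_\mu(\zeta)|\le C(1+|\operatorname{Im}\zeta|)^C$ uniformly in $\mu\ge1$.

Since $\Gamma$ decays exponentially on vertical lines, dominated convergence gives the limit $ve^{-v}$. For (2.8), move the contour to $c=\frac12$ when $v\le1$, and to $c=1+\frac1{2\beta}$ when $v\ge1$. A pole is crossed only in the second case and only for $\nu=\sigma$. It lies at $\zeta=1-i\mu/\beta$, and its residue is bounded by $C\mu^C|\Gamma(1-i\mu/\beta)|\le C$. ∎

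Let $U_n^\circ(t,t')$ be the propagator of (2.2) with the model coefficients. On compact subintervals of $t>0$, this equation is a bounded perturbation of the fractional heat equation. Put
$$
E=e^{2\pi\beta/\mu},\qquad t_0=\mu^{-\beta},\qquad (\mathsf Tw)(x)=e^{2\pi/\mu}w(e^{2\pi/\mu}x).
$$
The operator $\mathsf T$ is unitary, and (2.7) gives $U^\circ_n(Et,Et')=\mathsf T^{-1}U_n^\circ(t,t')\mathsf T$. The *period map* $M_n=\mathsf TU_n^\circ(Et_0,t_0)$ therefore satisfies
$$
U_n^\circ(E^jt_0,t_0)=\mathsf T^{-j}M_n^j,\qquad j\ge0. \tag{2.9}
$$

## 3. The limiting shear flow

For $0<\kappa<1$, define on $L^2(\mathbb R_y)$
$$
G=(\kappa^2-\partial_y^2)^{-\sigma/2},\qquad L=-i\sin y\,(1-G).
$$
The Bloch transform $f\mapsto\sum_le^{-2\pi il\eta}f(\cdot+2\pi l)$, $|\eta|\le\frac12$, decomposes $L$ into operators $L(\eta)$ on $L^2(0,2\pi)$. They depend norm-continuously on $\eta$. Translation by $2\pi$ becomes multiplication by $e^{2\pi i\eta}$. In the basis $e^{i(j+\eta)y}$,
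$$
(L(\eta)f)_j=\tfrac12(d_{j+1}f_{j+1}-d_{j-1}f_{j-1}),\qquad d_j=1-\big(\kappa^2+(j+\eta)^2\big)^{-\sigma/2}.
$$

**Lemma 3.1.** *There is $\kappa\in(0,1)$ with the following properties. The spectrum of $L(\eta)$ in the open right half-plane is either empty or consists of one real, algebraically simple eigenvalue $\lambda(\eta)$. Set $\lambda(\eta)=0$ in the first case. Then $\lambda(0)>0$, $\lambda$ is analytic near $0$, and*
$$
\lambda(\eta)\le\lambda(0)e^{-\eta^2/2}\qquad(|\eta|\le\tfrac12). \tag{3.1}
$$

*Proof.* Let $\kappa^2=1-\varepsilon^2$ with $0<\varepsilon\le\frac14$. For $j\ne0$ we have $c\le d_j\le1$, with an absolute constant $c>0$. Also, $d_0<0$ exactly when $|\eta|<\varepsilon$.

*Counting eigenvalues.* Write $L(\eta)=JD$, where $J$ is skew-adjoint and $D=\operatorname{diag}(d_j)$. Since $D-1$ is compact, the spectrum in the open right half-plane consists of isolated eigenvalues of finite algebraic multiplicity. Let $\mathcal E$ be a finite sum of the corresponding generalized eigenspaces.

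The group $e^{tL(\eta)}$ preserves $\sum d_j|f_j|^2$. Letting $t\to-\infty$ shows that this form vanishes on $\mathcal E$. If $f\in\mathcal E$ and $d_0|f_0|^2\ge0$, then $Df=0$. Thus $L(\eta)f=0$, and so $f=0$.

It follows that $\mathcal E=0$ for $|\eta|\ge\varepsilon$, and that $\dim\mathcal E\le1$ always. The eigenvalue, if present, is real because the matrix is real.

*The dispersion relation.* Let $|\eta|<\varepsilon$ and $\lambda>0$. Put $\rho_j=2\lambda/d_j$ and $h_j=d_jf_j$. The eigenvalue equation becomes
$$
\rho_jh_j=h_{j+1}-h_{j-1}.
$$
On $\ell^2(\{j\ge1\})$, let $(J_+h)_j=h_{j+1}-h_{j-1}$, with the term $h_0$ omitted. This operator is skew-adjoint, so $\operatorname{diag}(\rho_j)-J_+$ is coercive. Let $\psi$ solve $(\operatorname{diag}(\rho_j)-J_+)\psi=(1,0,0,\dots)$, and put $\Phi(\lambda,\eta)=\psi_1$. Then
$$
\operatorname{Re}\Phi=\sum_{j\ge1}\operatorname{Re}\rho_j\,|\psi_j|^2,\qquad
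\Phi=\cfrac1{\rho_1+\cfrac1{\rho_2+\cdots}} . \tag{3.2}
$$
The second formula holds because the finite sections of a coercive problem converge.

The equations with $j\ge1$ have a unique $\ell^2$ solution for given $h_0$, and it satisfies $h_1=-\Phi(\lambda,\eta)h_0$. The substitution $h_j\mapsto(-1)^jh_{-j}$ similarly gives $h_{-1}=\Phi(\lambda,-\eta)h_0$. Thus $\lambda$ is an eigenvalue exactly when
$$
\frac{2\lambda}{|d_0(\eta)|}=H(\lambda,\eta):=\Phi(\lambda,\eta)+\Phi(\lambda,-\eta). \tag{3.3}
$$

Suppose each $\rho_j$ is multiplied by a factor in $[\vartheta^{-1},\vartheta]$. By induction on its truncations, the continued fraction changes by a factor in the same interval. This has two consequences.

First, comparison with $\rho_j\equiv2\lambda$ gives $H\asymp\sqrt{1+\lambda^2}-\lambda$. So (3.3) has a positive root for every $|\eta|<\varepsilon$. This simple isolated eigenvalue is analytic in $\eta$ [20, Ch. VII].

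Second, the function $\Psi(x,\eta)=x-\log H(e^x,\eta)$ is nondecreasing and $2$-Lipschitz in $x$.

*Proof of (3.1).* There is an absolute $\eta_0>0$ such that $\operatorname{Re}(1/d_j)\ge\frac12$ for all $j\ne0$ and all complex $|\eta|\le\eta_0$. On this disc $H(\lambda,\cdot)$ is holomorphic and even. By (3.2) it has positive real part, so $|\operatorname{Im}\log H|<\pi/2$. The Borel–Carathéodory inequality and evenness give
$$
|\Psi(x,\eta)-\Psi(x,0)|\le C_0|\eta|^2\qquad(|\eta|\le\eta_0/2),
$$
with $C_0$ independent of $x$ and $\varepsilon$. Fix $\varepsilon\le\eta_0/2$ with $\varepsilon^{-2}\ge C_0+1$.

The function $s\mapsto(1-s)^{-\sigma/2}-1$ is convex and vanishes at $0$. Hence $|d_0(\eta)|\le(1-\eta^2/\varepsilon^2)|d_0(0)|$ for $|\eta|<\varepsilon$. With $x_\eta=\log\lambda(\eta)$, equation (3.3) reads $\Psi(x_\eta,\eta)=\log(|d_0(\eta)|/2)$. Therefore
$$
\Psi(x_\eta,0)\le\Psi(x_0,0)-\eta^2/\varepsilon^2+C_0\eta^2\le\Psi(x_0,0)-\eta^2 .
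$$
Monotonicity and the Lipschitz bound give $x_\eta\le x_0-\eta^2/2$. ∎

Fix this $\kappa$ from now on. Let
$$
a(s)=e^{-\beta s}\exp(-e^{-\beta s}).
$$
This positive function tends to $0$ at $\pm\infty$ and has a unique, nondegenerate maximum at $s=0$.

**Lemma 3.2.** *There is $A_0$ such that, for all $A\ge A_0$ and $S\ge1$,*
$$
I_j:=\int_{-S}^S\int_{-1/2}^{1/2}\exp\big(2\pi j[i\eta+Aa(s)\lambda(\eta)]\big)\,d\eta\,ds
$$
*satisfies $|I_j|\ge e^{9j}$ for all sufficiently large $j$.*

*Proof.* By (3.1), $a(s)\lambda(\eta)$ has a unique, nondegenerate maximum $f_*>0$ at the origin. Choose a small $\delta>0$ such that $\lambda$ is holomorphic near $|\eta|\le2\delta$ and the Hessian of $a\lambda$ is negative definite on $[-\delta,\delta]^2$. Outside the open square we have $a\lambda\le f_*-3c$, with $c>0$ independent of $S$.

Put $\varphi_A(s,\eta)=i\eta/A+a(s)\lambda(\eta)$. For large $A$, the implicit function theorem gives a critical point $(0,\eta_A)$ with complex $\eta_A=O(1/A)$. For $|s|\le\delta$, move the segment $[-\delta,\delta]$ of the $\eta$-contour to $\eta_A+[-\delta,\delta]$. When $A$ is large:

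- $\operatorname{Re}\varphi_A\le f_*-2c$ on the two connecting segments and on the part of the domain that was not moved;
- $\operatorname{Re}\varphi_A(0,\eta_A)\ge f_*-c\ge f_*/2$;
- $\operatorname{Re}\varphi_A$ has negative definite Hessian on the shifted square, so its maximum there is at the centre.

Laplace's method gives
$$
I_j=(C_A+o(1))\,j^{-1}\exp\big(2\pi Aj\,\varphi_A(0,\eta_A)\big),\qquad C_A\ne0 .
$$
It remains to require $\pi A_0f_*>9$. ∎

## 4. An unstable Floquet multiplier

We use the standard properties of Fredholm determinants [28, Ch. 3].

**Lemma 4.1.** *Let $M,\widetilde M$ be bounded operators on a Hilbert space, with $M-\widetilde M$ of trace class. Suppose $\|\widetilde M\|\le e^7$ and $M$ has spectral radius at most $e^8$. Then*
$$
|\operatorname{tr}(M^j-\widetilde M^j)|\le2je^{8j}\|M-\widetilde M\|_1\qquad(j\ge1).
$$

*Proof.* On $|\zeta|<e^{-8}$, the function
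$$
\mathcal D(\zeta)=\det\big[(1-\zeta M)(1-\zeta\widetilde M)^{-1}\big]=\det\big[1-\zeta(M-\widetilde M)(1-\zeta\widetilde M)^{-1}\big]
$$
is holomorphic and has no zeros. The inequality $|\det(1+X)|\le e^{\|X\|_1}$ gives $\operatorname{Re}\log\mathcal D\le\|M-\widetilde M\|_1$. Logarithmic differentiation gives
$$
\log\mathcal D(\zeta)=-\sum_{j\ge1}\frac{\zeta^j}{j}\operatorname{tr}(M^j-\widetilde M^j).
$$
Now apply Carathéodory's inequality: if $\sum_{j\ge1}a_j\zeta^j$ has real part at most $B$ on $|\zeta|<R$, then $|a_j|\le2BR^{-j}$. ∎

**Proposition 4.2.** *Suppose $A:=\beta\kappa K\ge A_0$. For all sufficiently large $\mu$, and even $n$ with $|n-\kappa\mu|\le1$, the spectral radius of $M_n$ exceeds $e^8$.*

*Proof.* Suppose this fails along a sequence $\mu\to\infty$. Constants in this proof do not depend on $\mu$.

**Step 1: rescaling.** Put $y=\mu\log r$ and $t=t_0e^{\beta\tau/\mu}$. Identify $\mathcal H_n$ unitarily with $L^2(\mathbb R_y)$ by $w=(\mu/2\pi)^{1/2}r^{-1}f(y)e^{in\phi}$. Then $\mathsf Tf=f(\cdot+2\pi)$, one period is $0\le\tau\le2\pi$, and $v=e^{-\beta(y-\tau)/\mu}$.

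By (2.7), the model equation becomes
$$
\partial_\tau f=-\frac{dt}{d\tau}\Lambda^\beta f+ipf-iqG_\mu f. \tag{4.1}
$$
Here $\Lambda^\beta$ is carried over by the identification, $G_\mu=\mu^\sigma\mathcal G_n$, and
$$
p=\frac{\beta Kn}{\mu}\operatorname{Re}\Big[\frac z\mu e^{iy}F_{\sigma,\mu}(v)\Big],\qquad
q=\frac{\beta Kn}{\mu}\operatorname{Re}\Big[\frac z\mu e^{iy}F_{0,\mu}(v)\Big].
$$
The real functions $p,q$ are uniformly bounded by (2.8). By (2.4), $\|G_\mu-G\|\to0$. Let $\mathcal U$ be the propagator of (4.1), and write $M=M_n=\mathsf T\mathcal U(2\pi,0)$.

**Step 2: a comparison operator.** Let $\Pi_N$ be the orthogonal projection that averages over each interval $\frac{2\pi}N[k,k+1)$. Let $\Omega$ be the union of the cells $2\pi[l,l+1)$ with $|2\pi l|\le\mu S$. The projection $\Pi=1_\Omega\Pi_N$ has rank $O(NS\mu)$.

We claim that $N$ and $S\ge1$ can be fixed so that, for all large $\mu$,
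$$
\sup_{0\le\tau\le2\pi}\|qG_\mu(1-\Pi)\|\le1. \tag{4.2}
$$
It suffices to make this norm small with $G$ in place of $G_\mu$. Write $1-\Pi=(1-\Pi_N)+1_{\Omega^c}\Pi_N$. Since $G$ is self-adjoint and maps $L^2$ to $H^1$, Poincaré's inequality gives $\|G(1-\Pi_N)\|\le C/N$. Also,
$$
\|qG1_{\Omega^c}\|\le C\sup_{|y|\ge\mu S/2}|q|+C\|1_{\{|y|\le\mu S/2\}}G1_{\Omega^c}\| .
$$
By (2.8), the first term is small for large $S$, uniformly in $\mu$. The second tends to $0$ as $\mu\to\infty$, because $G$ is convolution with an integrable kernel. This proves (4.2).

Let $\widetilde{\mathcal U}$ be the propagator of (4.1) with $G_\mu$ replaced by $G_\mu(1-\Pi)$, and put $\widetilde M=\mathsf T\widetilde{\mathcal U}(2\pi,0)$. The energy estimate and (4.2) give $\|\widetilde M\|\le e^{2\pi}<e^7$. Duhamel's formula gives
$$
M-\widetilde M=\mathsf T\int_0^{2\pi}\mathcal U(2\pi,\tau)(-iqG_\mu)\,\Pi\,\widetilde{\mathcal U}(\tau,0)\,d\tau. \tag{4.3}
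$$
Hence $\|M-\widetilde M\|_1\le C\mu$. By Lemma 4.1,
$$
\mu^{-1}|\operatorname{tr}(M^j-\widetilde M^j)|\le Cje^{8j}, \tag{4.4}
$$
with $C$ independent of $j$ and $\mu$.

**Step 3: local limits.** Let $l=l_\mu$ be integers with $2\pi l/\mu\to s\in(-S,S)$. Conjugate all operators by $X\mapsto\mathsf T^lX\mathsf T^{-l}$. This leaves $G_\mu$ and $\mathsf T$ unchanged. The conjugated $\Pi$ tends strongly to $\Pi_N$. By Lemma 2.2, the conjugated $p$ and $q$ tend boundedly and pointwise to $-Aa(s)\sin y$.

The conjugated heat propagators on $0\le\tau\le2\pi$ tend strongly to the identity. Indeed, let $f\in C_c^\infty(\mathbb R)$. The function $w$ corresponding to $\mathsf T^{-l}f$ is supported in a fixed annulus and satisfies $\|w\|_{H^k}\le C_k\mu^k$. Thus $\|\Lambda^\beta w\|\le C\mu^\beta$, whereas the elapsed physical time is $O(\mu^{-\beta-1})$. Density and contractivity give the claim.

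The Dyson series of $\mathcal U$ and $\widetilde{\mathcal U}$ about the heat propagator converge uniformly in $\mu$, so we may pass to the limit term by term. The conjugated propagators converge strongly to
$$
e^{(\tau-\tau')Aa(s)L}\quad\text{and}\quad e^{(\tau-\tau')Aa(s)\widetilde L},\qquad \widetilde L=L-i\sin y\,G\Pi_N .
$$
The strong limits of the conjugated $M$ and $\widetilde M$ have Bloch fibres
$$
M(s,\eta)=e^{2\pi i\eta}e^{2\pi Aa(s)L(\eta)},\qquad \widetilde M(s,\eta)=e^{2\pi i\eta}e^{2\pi Aa(s)\widetilde L(\eta)}.
$$
These are norm-continuous on $[-S,S]\times[-\frac12,\frac12]$, so the bound $\|\widetilde M(s,\eta)\|\le e^{2\pi}$ holds everywhere there. Their difference is uniformly bounded in trace norm, because $L(\eta)-\widetilde L(\eta)$ has rank at most $N$.

**Step 4: convergence of traces.** Fix $j$. By telescoping, (4.3) and cyclicity of the trace, $\operatorname{tr}(M^j-\widetilde M^j)=\operatorname{tr}(Z_\mu\Pi)$, where
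$$
Z_\mu=\sum_{k=0}^{j-1}\int_0^{2\pi}\widetilde{\mathcal U}(\tau,0)\widetilde M^{j-1-k}M^k\,\mathsf T\,\mathcal U(2\pi,\tau)(-iqG_\mu)\,d\tau .
$$
Let $e_1,\dots,e_N$ be the normalized indicators of the $N$ subintervals of $[0,2\pi)$. Then
$$
\operatorname{tr}(Z_\mu\Pi)=\sum_{|2\pi l|\le\mu S}\ \sum_{k=1}^N\langle\mathsf T^lZ_\mu\mathsf T^{-l}e_k,e_k\rangle .
$$
The inner sum is bounded uniformly in $l$ and $\mu$. When $2\pi l/\mu\to s\in(-S,S)$, Step 3 shows that it tends to $\sum_k\langle Z(s)e_k,e_k\rangle$. Here $Z(s)$ is built from the limit operators by the same formula as $Z_\mu$.

The Bloch transform of $e_k$ equals $e_k$ for every $\eta$. Applying the same trace identity in each fibre gives
$$
\sum_k\langle Z(s)e_k,e_k\rangle=\int_{-1/2}^{1/2}\operatorname{tr}\big(M(s,\eta)^j-\widetilde M(s,\eta)^j\big)\,d\eta .
$$
Regard the inner sum as a step function of $s=2\pi l/\mu$. Bounded convergence and (4.4) yield
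$$
\Big|\int_{-S}^S\int_{-1/2}^{1/2}\operatorname{tr}\big(M(s,\eta)^j-\widetilde M(s,\eta)^j\big)\,d\eta\,ds\Big|\le Cje^{8j}\qquad(j\ge1). \tag{4.5}
$$

**Step 5: contradiction.** By Lemma 3.1 and the spectral mapping theorem, the only possible spectrum of $M(s,\eta)$ outside the closed unit disc is the simple eigenvalue
$$
\zeta(s,\eta)=\exp\big(2\pi[i\eta+Aa(s)\lambda(\eta)]\big).
$$
The trace in (4.5) equals
$$
\frac1{2\pi i}\oint\zeta^j\operatorname{tr}\big[(\zeta-M)^{-1}(M-\widetilde M)(\zeta-\widetilde M)^{-1}\big]\,d\zeta
$$
over a large circle, with all operators evaluated at $(s,\eta)$.

Near any given parameter value, we can shrink this circle to a fixed circle of radius in $(e^{2\pi},e^7)$ on which both resolvents are uniformly bounded. This picks up the residue $\zeta(s,\eta)^j$ if the eigenvalue lies outside the smaller circle. Otherwise $|\zeta(s,\eta)|^j\le e^{7j}$. By compactness of the parameter set,
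$$
\operatorname{tr}\big(M(s,\eta)^j-\widetilde M(s,\eta)^j\big)=\zeta(s,\eta)^j+O(e^{7j})
$$
uniformly in $s,\eta,j$. So (4.5) gives $|I_j|\le Cje^{8j}$ for all $j$, contradicting Lemma 3.2. ∎

## 5. Growth for the truncated vortex

Set $K_0=A_0/(\beta\kappa)$. Fix $K\ge K_0$, and fix $\mu\ge\beta$ large enough for Proposition 4.2. From now on constants may depend on $K,\mu,\chi,c_*$.

Let $U(t,t')$ be the direct sum, over even $n$, of the propagators of (2.2) with the true coefficients.

**Proposition 5.1.** *There are $\omega>\mu/\beta$, an even $n_*\neq0$ and $T_0\in(0,1]$ such that:*

1. *$\|U(t,t')\|\le C(t/t')^{\omega+1/2}$ for $0<t'\le t\le1$;*
2. *the linearized equation has a real solution $W$ on $(0,T_0]$, with values in $\mathcal H_{n_*}\oplus\mathcal H_{-n_*}$, such that $\|W(t)\|\asymp t^\omega$.*

*Proof.* **High modes.** As in [7], the symmetric part of the nonlocal term is essentially a commutator. In the variable $\log r$, (2.4) gives
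$$
\mathcal G_n=G_n^0+O(|n|^{-\sigma-1}),\qquad G_n^0=(n^2-\partial^2)^{-\sigma/2}.
$$
The operator $G^0_n$ is self-adjoint, and its kernel has first absolute moment $C|n|^{-\sigma-1}$. Lemma 2.2 gives $|b_0^\circ|+|r\partial_rb_0^\circ|\le C/t$. Hence $\|[b_0^\circ,G_n^0]\|\le Ct^{-1}|n|^{-\sigma-1}$.

The term $inb_\sigma$ is skew-adjoint. Using Lemma 2.1 and (2.5), we find that solutions of (2.2) satisfy
$$
\frac d{dt}\|w\|\le\Big(\frac C{|n|^\sigma t}+C\Big)\|w\| ,
$$
with $C$ independent of $n$. So there is $n_0\ge\kappa\mu+1$ such that $\|U(t,t')|_{\mathcal H_n}\|\le Ct/t'$ uniformly for $|n|>n_0$.

**Low modes.** Define $\omega$ by letting $E^\omega$ be the largest spectral radius of $M_n$ among even $|n|\le n_0$. Let it be attained at $n_*$. Proposition 4.2 gives
$$
\omega>\frac{8\mu}{2\pi\beta}>\frac\mu\beta\ge1.
$$
Since $M_0$ is a contraction, $n_*\ne0$.

By scaling, (2.9) and the spectral radius formula,
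$$
\|U_n^\circ(t,t')\|\le C(t/t')^{\omega+1/2}\qquad(|n|\le n_0,\ 0<t'\le t). \tag{5.1}
$$
By Lemma 2.1, the true and model generators on these modes differ by operators $B_n(t)$ that are bounded uniformly in $t$. Duhamel's formula and Grönwall's inequality give (5.1) for the true propagators when $t\le1$. This proves item 1.

**The growing solution.** The operator $b_0^\circ(t)\mathcal G_{n_*}$ is compact, because $b_0^\circ$ vanishes as $\log r\to\pm\infty$ and $g_{n_*}$ vanishes at infinity. Without this term the model evolution is contractive. By Duhamel's formula, $M_{n_*}$ is a contraction plus a compact operator. It therefore has an eigenvalue $\zeta_*$ with $|\zeta_*|=E^\omega$.

Evolve an eigenvector from time $t_0$, and extend it to all $t>0$ by $W^\circ(Et)=\zeta_*\mathsf T^{-1}W^\circ(t)$. This is a nonvanishing solution of the model equation, and $\|W^\circ(t)\|\asymp t^\omega$. Now solve
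$$
W_1(t)=W^\circ(t)+\int_0^tU^\circ_{n_*}(t,t')B_{n_*}(t')W_1(t')\,dt'
$$
in the norm $\sup_{0<t\le T_0}t^{-\omega}\|W_1(t)\|$. By (5.1), the integral operator has norm at most $CT_0$. For small $T_0$ we obtain a solution of (2.2) with $\|W_1-W^\circ\|\le Ct^{\omega+1}$.

Take $W=\operatorname{Re}W_1$. Since $n_*\ne0$, we have $\|W\|=\|W_1\|/\sqrt2$. Decreasing $T_0$ if necessary gives item 2. ∎

## 6. Proof of Theorem 1

Write $\ell=t^{1/\beta}\le1$ and $Y_s=\|\Lambda^sw\|$. Since $t^\omega\le\ell^\mu$, we can afford to lose any power of $\ell$ that does not depend on $\mu$.

The datum is a compactly supported distribution of order at most $\lceil\beta\rceil$. The kernel of $e^{-\Lambda^\beta}$ and all its derivatives are $O(\langle x\rangle^{-2})$. Put $Q=\lceil\beta\rceil+2$. Scaling the kernel, and using Fourier inversion for $\bar u$, gives
$$
\langle x\rangle^2|\nabla^k\bar\theta|+|\nabla^k\bar u|\le C_k\ell^{-Q-k}\qquad(k\ge0). \tag{6.1}
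$$

**Lemma 6.1.** *Let $w$ be a real even solution of (2.1), with values in $\dot H^{-1}\cap H^\infty$, on an interval $I\subset(0,1]$. If $\iota=1$, assume $Y_{-1}+Y_3\le1$ on $I$. For an integer $k\ge3$, put $P_k=(k+1)(Q+k+1)/\beta$. Then*
$$
Y_{-1}'\le C\ell^{-Q-1}Y_0, \tag{6.2}
$$
$$
Y_k(t)\le\max\Big\{Y_k(t'),\ C_k\sup_{[t',t]}\ell^{-P_k}Y_{-1}\Big\}\qquad\text{if }[t',t]\subset I, \tag{6.3}
$$
$$
Y_k(t)\le C_k\ell^{-P_k}\sup_{[t/2,t]}Y_{-1}\qquad\text{if }[t/2,t]\subset I. \tag{6.4}
$$

*Proof.* Since $0\le\alpha\le1$, we have $\|Vw\|_{H^k}+\|w\|_{H^k}\le C(Y_{-1}+Y_k)$. In particular, $Vw$ and $w$ are bounded in $W^{1,\infty}$ when $\iota=1$. Therefore
$$
\|\operatorname{div}((\bar u+\iota Vw)w)\|_{\dot H^{-1}}\le C\ell^{-Q}Y_0 .
$$
The function $F=Vw\cdot\nabla\bar\theta=r^{-1}\partial_r\bar\theta\,\partial_\phi\Lambda^{-\sigma}w$ has mean zero on every circle centred at $0$. Poincaré's inequality on circles and duality give $\|F\|_{\dot H^{-1}}\le\|rF\|$. By (2.5) and (6.1),
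$$
\|F\|_{\dot H^{-1}}\le C\|r^\sigma\partial_r\bar\theta\|_{L^\infty}Y_0\le C\ell^{-Q-1}Y_0 .
$$
These two bounds prove (6.2).

Next use (6.1), incompressibility and the standard commutator bound
$$
\|[\nabla^k,X\cdot\nabla]w\|\le C\big(\|\nabla X\|_{L^\infty}\|\nabla^kw\|+\|\nabla^kX\|\,\|\nabla w\|_{L^\infty}\big)
$$
with $X=Vw$. The energy estimate of order $k$ is
$$
\tfrac12(Y_k^2)'+Y_{k+\beta/2}^2\le C\ell^{-Q-k-1}(Y_{-1}+Y_k)Y_k .
$$
With $\delta=\beta/(k+1)$, interpolation gives $Y_{k+\beta/2}^2\ge Y_k^{2+\delta}Y_{-1}^{-\delta}$. Hence, for a large constant $C_k$,
$$
Y_k'\le-\tfrac12Y_k^{1+\delta}Y_{-1}^{-\delta}\qquad\text{whenever }Y_k> C_k\ell^{-P_k}Y_{-1}.
$$
This proves (6.3). Integrating the same inequality on $[t/2,t]$ gives
$$
Y_k(t)\le C(\ell^{-P_k}+t^{-1/\delta})\sup_{[t/2,t]}Y_{-1}.
$$
Since $t^{-1/\delta}=\ell^{-k-1}\le\ell^{-P_k}$, this proves (6.4). ∎

Put $P=Q+1+P_3$, which depends only on $\beta$. Our last requirement on $\mu$ is $\mu\ge2P$. It ensures that
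$$
\ell^{-2P}t^\omega\le1,\qquad \ell^{-P}t^\omega\le t^{\mu/(2\beta)}. \tag{6.5}
$$

**Regularity of $W$.** The $\dot H^{-1}$ bounds on the linear terms in the last proof use only the $L^2$ norm. Write Duhamel's formula for $W$ with respect to the heat semigroup, starting at $t'$, and let $t'\to0$. This gives $\|W(t)\|_{\dot H^{-1}}\le C\ell^{-Q-1}t^\omega$.

Now approximate $W(t/2)$ in $L^2\cap\dot H^{-1}$ by even data in $H^\infty\cap\dot H^{-1}$. The corresponding linear solutions are smooth. They converge to $W$ in $L^2\cap\dot H^{-1}$ on $[t/2,t]$, by Proposition 5.1 and (6.2). Applying (6.4) to them shows that $W(t)\in H^\infty$ and
$$
\|W(t)\|_{\dot H^{-1}\cap H^3}\le C\ell^{-P}t^\omega .
$$

**Approximate solutions.** Let $t_j\downarrow0$. Let $w_j$ solve (2.1) with $\iota=1$ and $w_j(t_j)=W(t_j)$. By the standard energy method, there is a unique local solution in $\dot H^{-1}\cap H^\infty$. It is even, and it continues as long as $Y_{-1}+Y_3$ stays bounded.

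Fix a small $T\le T_0$. Consider the maximal subinterval of $[t_j,T]$, starting at $t_j$, on which
$$
\|w_j-W\|\le t^\omega,\qquad Y_{-1}+Y_3\le1. \tag{6.6}
$$
On this interval $Y_0\le Ct^\omega$. Then (6.2), (6.3) and the bounds for $W(t_j)$ give
$$
Y_{-1}\le C\ell^{-Q-1}t^\omega,\qquad Y_{-1}+Y_3\le C\ell^{-P}t^\omega. \tag{6.7}
$$
By (6.5),
$$
\|Vw_j\cdot\nabla w_j\|\le C\ell^{-2P}t^{2\omega}\le Ct^\omega.
$$
Duhamel's formula, applied mode by mode, and Proposition 5.1 give
$$
\|w_j(t)-W(t)\|\le C\int_{t_j}^t(t/t')^{\omega+1/2}(t')^\omega\,dt'\le Ct^{\omega+1}. \tag{6.8}
$$
All constants are independent of $j$ and $T$. For small $T$, the bounds (6.7) and (6.8) strictly improve (6.6). So $w_j$ exists and satisfies these bounds on all of $[t_j,T]$.

**The limit.** By (6.4) and the equation, $w_j$ and $\partial_tw_j$ are bounded in every $\dot H^{-1}\cap H^k$ on compact subintervals of $(0,T]$, for large $j$. A subsequence converges weakly in these spaces, locally uniformly in time. By Rellich's theorem, $w_j$ and $Vw_j$ then converge locally uniformly together with all spatial derivatives.

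The limit $w$ is a smooth solution of (2.1) with $\iota=1$ on $(0,T]$, and it satisfies (6.7) and (6.8). Put $\theta=\bar\theta+w$. The first bound in (1.3) follows from (6.5) and (6.7). Since $\bar u\cdot\nabla\bar\theta=0$, we also have
$$
\|u\cdot\nabla\theta\|\le C\ell^{-Q-1}\ell^{-P}t^\omega\le C .
$$

Finally, $\|W\|\asymp t^\omega$ and $\|w-W\|\le Ct^{\omega+1}$. After decreasing $T$, the component of $\theta(t)$ in $\mathcal H_{n_*}$ is nonzero for every $t\in(0,T]$. The equation and the datum are rotation invariant. Rotations through the angles in $[0,2\pi/|n_*|)$ therefore give pairwise distinct solutions with datum $\theta_0$. ∎

## 7. Proofs of the corollaries

**Corollary 2.** Here $\theta_0\in L^2\cap L^\infty$. Thus $\bar\theta$ is bounded and lies in $C_tL^2\cap L_t^2\dot H^{1/2}$. By (1.3), the same holds for $\theta$ on $[0,T]$. For $0<t'<t$, smoothness gives
$$
\|\theta(t)\|^2+2\int_{t'}^t\|\Lambda^{1/2}\theta\|^2=\|\theta(t')\|^2 .
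$$
Continuity in $L^2$ allows $t'\to0$.

The critical SQG equation on $\mathbb R^2$ has a global smooth solution for every datum in $H^1$ [12]. Apply this to $\theta(T)\in H^\infty$. The continuation satisfies the energy equality and the maximum principle. ∎

**Corollary 3.** With mean zero, $\widehat{\theta_0}(\xi)$ is $O(|\xi|)$ near $0$ and $O(|\xi|^{-2-\gamma})$ at infinity. So $\theta_0\in\dot H^s$ for $-1\le s<1+\gamma$, and $\bar\theta$ lies in the stated spaces. The same holds for $\theta$ by (1.3), because $s+\beta/2<2$.

For $s=0$ and for $s=\frac{\alpha-2}2$, the nonlinear term drops out of the $\dot H^s$ energy identity at positive times. Whenever such an $s$ is less than $1+\alpha-\beta$, continuity in $\dot H^s$ extends the identity to time zero. The three items correspond to $(\alpha,s)=(1,0)$, $(1,-\frac12)$ and $(0,-1)$. In the last case $\|\theta\|_{\dot H^{-1}}=\|u\|$. ∎

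**Corollary 4.** Take $\alpha=0$ and $\beta=2$, and choose $c_*$ so that $\theta_0$ has mean zero. The velocity $u_0=V\theta_0$ is azimuthal and smooth away from $0$. It vanishes for large $|x|$, since the total circulation is zero. The identity $\nabla^\perp\cdot(x^\perp|x|^z)=(z+2)|x|^z$ shows that near the origin
$$
u_0(x)=K\mu^2\sin(\mu\log|x|)\frac{x^\perp}{|x|^2}+\text{a smooth field}.
$$
Thus $|u_0|\le C/|x|$, and $\bar u=e^{t\Delta}u_0$ satisfies the stated bounds. By (1.3), $u-\bar u=Vw$ is bounded in $H^4$ and tends to $0$ there as $t\to0$. Since $u(T)\in H^\infty$, the classical two-dimensional theory continues each solution smoothly for all time. ∎
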